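\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bX}{\breve{X}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Hom}{\operatorname{Hom}}
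\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Real Lagrangians and Frobenius]{Real Lagrangians in Calabi--Yau hypersurfaces are mirror to Frobenius direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Calabi--Yau hypersurface of dimension $n\geq 3$ in a smooth toric Fano variety, and let $\bX$ be its Batyrev mirror, with the standard real structure. We determine the sheaf on $X$ which corresponds to the real locus of $\bX$ under the homological mirror symmetry of Ganatra--Hanlon--Hicks--Pomerleano--Sheridan, provided that the real locus is spin, as it always is for threefolds. In every characteristic this sheaf is a vector bundle of rank $2^n$. In characteristic two it is the direct image of $\cO_X$ under the Frobenius morphism. It follows that the Hodge cohomology of $X$ is the first page of a spectral sequence converging to the mod $2$ Floer cohomology of the real locus. For the quintic, the first Floer cohomology group is isomorphic to $H^1(X,\Omega^2_X)$.
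\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a mirror pair $(X,\bX)$ of Calabi--Yau $n$-folds, homological mirror symmetry turns Lagrangian submanifolds of $\bX$ into complexes of coherent sheaves on $X$. If $\bX$ is defined over $\RR$, it comes with a distinguished Lagrangian, its real locus
\[
R:=\bX(\RR).
\]
In the Strominger--Yau--Zaslow picture $R$ is the multi-section of $2$-torsion points. Arg\"uz and Prince \cite{AP19,AP} studied this multi-section for the mirror quintic. They found that its first mod $2$ Betti number is the Hodge number $h^{2,1}=101$ of the quintic. They also predicted that its non-trivial component is mirror to a sheaf of rank seven orthogonal to $\cO_X$, and left the determination of such sheaves open.

In this paper we identify the mirror of $R$. We work with the compact Batyrev pairs for which homological mirror symmetry is proved in \cite{GHHPS}; the hypotheses are recalled in \S\ref{sec:hms}. Thus $X$ is an anti-canonical hypersurface in a smooth toric Fano variety over an algebraically closed field $\KK$ of Novikov type, $n\geq 3$, and there is a fully faithful functor $\Phi$ from $D^b(X)$ to the derived Fukaya category of $\bX$. We assume throughout that $R$ is spin. This is no restriction when $n=3$.

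\begin{theorem}[See Theorems~\ref{thm:bc} and~\ref{thm:frob} below]\label{thm:A}
Suppose that $\KK$ has characteristic two, and let $\Fr\colon X\to X$ be the absolute Frobenius morphism. Then $R$ admits a self-dual bounding cochain $b$, and for every such $b$
\[
(R,b)\;\cong\;\Phi(\Fr_*\cO_X).
\]
\end{theorem}

\begin{theorem}[See Theorems~\ref{thm:bc} and~\ref{thm:bundle} below]\label{thm:B}
In any characteristic $R$ admits a bounding cochain, and for every bounding cochain $b$ we have $(R,b)\cong\Phi(\cE)$ for a vector bundle $\cE$ of rank $2^n$ with
\[
h^i(X,\cE(k))=h^i(X,\cO_X(2k))\qquad\text{for all $i$ and all $k\neq 0$.}
\]
\end{theorem}

No assumption is made on the holomorphic discs bounded by $R$. Theorem~\ref{thm:A} explains why Hodge numbers of $X$ appear in the cohomology of $R$ modulo $2$: it yields a spectral sequence
\[
\textstyle\bigoplus_p H^q(X,\Omega^p_X)\;\Longrightarrow\;HF^q(R,R),
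\]
see Corollary~\ref{cor:ss}. In \S\ref{sec:quintic} we check the hypotheses for the mirror quintic, resolved by the standard triangulation of the two-dimensional faces, and obtain the following.

\begin{corollary}[See Corollary~\ref{cor:quintic} below]
The real locus of the mirror quintic is the union of a sphere, mirror to $\cO_X$, and one further component, mirror to a simple vector bundle of rank seven orthogonal to $\cO_X$. In characteristic two this bundle is $\Fr_*\cO_X/\cO_X$, the bundle of locally exact one-forms, and $HF^1(R,R)\cong H^1(X,\Omega_X^2)$.
\end{corollary}

Our $R$ is always the real locus of the algebraic variety. We do not compare it with the topological model of \cite{AP}, and we do not claim that the rank seven bundle is spherical; see Remark~\ref{rem:b1}.

The isomorphism of Theorem~\ref{thm:A} is given by a formula. Complex conjugation induces a contravariant functor $\dagger$ on the Fukaya category, which fixes $R$ and exchanges the spheres $L_{k}$ and $L_{-k}$ mirror to $\cO(k)$ and $\cO(-k)$. We show that in characteristic two the squaring map
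\begin{equation}\label{eq:square}
HF^0(L_{-k},R)\longrightarrow HF^0(L_{-k},L_k)=H^0(X,\cO(2k)),\qquad x\longmapsto x^\dagger\circ x,
\end{equation}
is additive and bijective, and turns multiplication by $s$ into multiplication by $s^2$. To define it, $R$ must be a self-dual object in characteristic two, where the usual proof of unobstructedness fails because it divides by $2$. In \S\ref{sec:real} we show that self-dual bounding cochains form a finite scheme over a power series ring over the $2$-adic integers, and specialise from characteristic zero. In \S\ref{sec:exact} we compute \eqref{eq:square} in the large volume limit. Theorems~\ref{thm:B} and~\ref{thm:A} are then proved in \S\ref{sec:bundle} and \S\ref{sec:frob}.

\subsection*{Related work}
The mod $2$ cohomology of real loci has been related to Hodge numbers by topological and tropical methods in \cite{CBM,AP19,AP,RS,MR}. Our spectral sequence is a Floer-theoretic counterpart of that of Renaudineau--Shaw \cite{RS}. That conjugation should be mirror to dualisation was proposed in \cite{CBMS}. Its action on Floer theory, and the unobstructedness of real loci in characteristic zero, are due to Fukaya--Oh--Ohta--Ono \cite{FOOO17}; see also \cite{So,Sh}. The positive component of $R$ is known to be mirror to $\cO_X$ \cite{Ab06,GHHPS}, and Bai--Haney \cite{BH} have recently used it to construct mirror functors for more general toric degenerations. Matrix factorisations mirror to $\RR\PP^n\subset\CC\PP^n$ are computed in \cite{CHL,AC}, and one mirror to the real Fermat quintic is proposed in \cite{MW}.

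Two earlier ideas lie behind our argument. The map \eqref{eq:square} is modelled on Seidel's equivariant pair-of-pants product \cite{Se15}; localisation for anti-symplectic involutions is developed in \cite{He,BSWX}, although we need no equivariant Floer theory. For toric varieties, torsion points of the mirror torus index the summands of toric Frobenius direct images, an observation of Bondal; see \cite{HHL}.

\section{Batyrev mirror symmetry from a homological perspective}\label{sec:hms}

We collect the results which we use as input. Let $M$ and $N$ be dual lattices of rank $n+1\geq4$. Let $\Delta\subset M_\RR$ be a reflexive polytope whose face fan $\Sigma$ is smooth. The letter $\alpha$ always denotes a vertex of $\Delta$. Let $\nabla=\{p:\langle\alpha,p\rangle\geq-1\text{ for all }\alpha\}$ be the dual polytope, and $P$ the set of its lattice points on faces of codimension at least two. Let $\mathbf P$ be the toric Fano variety of $\Sigma$, with toric boundary $\partial\mathbf P$ and anti-canonical bundle $\cO(1)$. Fix $\kappa\in\RR_{>0}^P$ and a prime field $\Bbbk$ which satisfy the conditions of \cite[\S1.2]{GHHPS}:
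\begin{itemize}
\item[(H1)] The heights $\kappa$ induce a projective simplicial refinement $\Sigma_\kappa$ of the face fan of $\nabla$, with ray generators $P$. Its toric variety is smooth away from the preimage of the torus fixed points of the unrefined one. (Smoothness is automatic if $n=3$.)
\item[(H2)] The characteristic of $\Bbbk$ divides neither the normalised volume of a simplex of the resulting subdivision of $\nabla$, nor the index in $N$ of the lattice generated by $P$.
\end{itemize}
The connectedness condition of \cite{GHHPS} holds because the proper faces of $\Delta$ are unimodular simplices.

For a large real number $t$, let $\bX$ be the closure of
\[
\textstyle H=\{\sum_\alpha z^\alpha=t\}\subset N\otimes\CC^*
\]
in the toric variety of $\Sigma_\kappa$. It is a smooth Calabi--Yau $n$-fold, with boundary $D=\bigcup_{p\in P}D_p$ and a toric K\"ahler form $\omega$ dual to $\sum\kappa_pD_p$. Complex conjugation $\tau$ is an anti-symplectic involution with fixed locus $R$. The holomorphic volume form is real, so it orients $R$, and we grade $R$ by the phase function $0$. We fix a spin structure on $R$.

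Let $\KK$ be the completed algebraic closure of the Novikov field over $\Bbbk$, with formal variable $q$ and real exponents. Let $\OO\supset\fm$ be its valuation ring and maximal ideal.

We use the relative Fukaya category of Perutz--Sheridan \cite{PS}, a curved $A_\infty$ category over a power series ring with integer coefficients. Its objects are closed exact Lagrangian branes in a large Liouville domain $W\subset H$, and it deforms the exact Fukaya category of $W$. It is defined using an auxiliary system of divisors disjoint from $W$. After base change to $\OO$ it is independent of all choices \cite[\S\S1.2--1.4]{PS}. The following is the unconditional part of the main theorem of \cite{GHHPS}, together with the two steps of its proof described in \cite[\S1.6]{GHHPS}.

\begin{theorem}[\cite{GHHPS}]\label{thm:GHHPS}
There are graded exact Lagrangian spheres $L_k\subset W$, $k\in\ZZ$, and an anti-canonical hypersurface $\cX\subset\mathbf P_\OO$, with special fibre $\partial\mathbf P$ and smooth generic fibre $X$, such that:
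\begin{itemize}
\item[(a)] Over any field, $L_k\mapsto\cO(k)$ identifies the full subcategories of the exact Fukaya category of $W$ and of $D^b(\partial\mathbf P)$ on these objects. It matches the grading by $N=\pi_1(N\otimes\CC^*)$ with the grading by torus weights.
\item[(b)] For suitable bounding cochains on the $L_k$, the identification \textup{(a)} over $\Bbbk$ lifts to an $\OO$-linear quasi-equivalence between the corresponding subcategories of the relative Fukaya category and of perfect complexes on $\cX$.
\item[(c)] Over $\KK$ this extends to a fully faithful functor $\Phi$ on $D^b(X)$ with $\Phi(\cO(k))=L_k$.
\end{itemize}
\end{theorem}

We also need the construction of the spheres, which is in \cite[\S2, \S4.4]{GHHPS} and follows \cite{Ab06,Zh}. Write $z=\exp(u+2\pi i\theta)$ with $u\in N_\RR$ and $\theta\in N_\RR/N$. One deforms $H$ to a tailored hypersurface
\[
\textstyle\sum_\alpha c_\alpha(u)\,e^{2\pi i\langle\alpha,\theta\rangle}=c_0(u),
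\]
where the coefficients are non-negative and are cut off where they are small. One also deforms the K\"ahler potential to an adapted convex function $\varphi(u)$. The Liouville form is then a constant multiple of $\langle\xi,d\theta\rangle$, where $\xi=d\varphi(u)\in M_\RR$. Both deformations involve only real functions of $u$, so Moser's argument can be made $\tau$-equivariant. After rescaling, we may therefore regard a large $\tau$-invariant Liouville domain $U$ of the tailored hypersurface as an exactly embedded subdomain of $W$, and $U\subset H$ is an equivariant homotopy equivalence. We use three properties of this model.
\begin{itemize}
\item[(G1)] The locus $\theta=0$ is a sphere $B$, star-shaped in the coordinate $\xi$. Call $\alpha$ \emph{active} at $u\in B$ if $u\in\operatorname{supp}c_\alpha$. In that case $\xi$ lies in the open star of $\alpha$ in $\Sigma$.
\item[(G2)] The skeleton of $U$ is the union, over the non-zero cones $\sigma\in\Sigma$, of the sets of $(u,\theta)$ with $u\in B$, $\xi\in\sigma$ and $\langle\alpha,\theta\rangle\in\ZZ$ for all $\alpha\in\sigma$.
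\item[(G3)] Let $h$ be a mollification, at a small scale $\delta$, of the support function of $-\nabla$. It is convex, and $\langle\alpha,dh(\xi)\rangle=1$ wherever $\alpha$ is active. Up to exact isotopy and the sign convention for $\theta$,
\[
L_k=\{(u,\,k\,dh(\xi)):u\in B\}\subset U.
\]
\end{itemize}
In particular $\tau(L_k)=L_{-k}$, and $L_0$ is a component of $R$. Shifting $\Phi$ if necessary, we assume that $L_0$ has phase $0$.

\section{The real Lagrangian $R$ in the Fukaya category of $\bX$}\label{sec:real}

The real locus meets $D$, so it is not an object of the category in Theorem~\ref{thm:GHHPS}. We enlarge that category by choosing auxiliary divisors without real points.

\begin{construction}\label{con:F}
Choose very ample divisors $\delta_1,\dots,\delta_m$ which are positive combinations of the $D_p$ and span $\RR^P$, and numbers $a_j>0$ with $\sum\kappa_pD_p=2\sum a_j\delta_j$. Let $\sigma_j$ be a real section defining $\delta_j$, and let $Q_j$ be a generic positive definite quadratic form in a real basis of $H^0(\bX,\cO(\delta_j))$. For small generic $\epsilon>0$ put
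\[
Y_j=\{\sigma_j^2+\epsilon Q_j=0\},\qquad\textstyle Y=\bigcup_jY_j .
\]
By Bertini's theorem $Y$ has simple normal crossings. It is $\tau$-invariant and disjoint from $W\cup R$. Correcting the K\"ahler potential on $H$ by a multiple of $\sum a_j\log|1+\epsilon Q_j/\sigma_j^2|$ gives a $\tau$-invariant exhausting potential for $\omega$ on $\bX\setminus Y$. Let $W'\supset W\cup R$ be a large sublevel set. Its Liouville form is anti-invariant, so it vanishes on $R$. On $W$ it differs from the old form by an exact form, since $1+\epsilon Q_j/\sigma_j^2$ is close to $1$ there.

Take $n+1$ generic small real perturbations of each $Y_j$. These form a system of divisors in the sense of \cite[\S1.1]{PS} for both $W$ and $W'$. We let $\cF$ be the resulting relative Fukaya category of $W'\subset\bX$. It is linear over $\ZZ[[r]]=\ZZ[[r_1,\dots,r_m]]$, where $r_j$ records intersections with $Y_j$. We define $\cF_\OO$ and $\cF_\KK$ by $r_j\mapsto q^{a_j}$.

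For branes in $W$ we choose perturbation data which satisfy the conditions along the collars of both $W$ and $W'$. A disc with boundary in $W$ has $\sum a_jY_j$ and $\sum\kappa_pD_p$ of equal degree on it. So these branes span a full subcategory of $\cF_\OO$ which is a model of the category in Theorem~\ref{thm:GHHPS}. We regard $\Phi$ as taking values in the split-closed derived category of objects of $\cF_\KK$ with bounding cochains.
\end{construction}

For each brane $L$ we include in $\cF$ a separate object $L^\dagger$, supported on $\tau(L)$, with the transported spin structure and the negative of the transported phase. For tuples of such objects we use the perturbation data obtained by reflecting the disc and applying $\tau$, and for mixed tuples we choose generic data. This is possible because $\tau$ preserves each auxiliary divisor. No datum has to be invariant, so there is no issue of equivariant transversality.

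Reflection identifies the moduli spaces, and so defines a strict contravariant isomorphism $\dagger$ from the original objects to the new ones. The signs are computed in \cite{FOOO17} and \cite[Appendix~B]{Sh}. Written as for differential graded categories, they have the following consequences.
\begin{itemize}
\item[(D1)] If $b$ has degree one and curvature $\mathsf m(b)=\sum_{i\geq0}\mu^i(b,\dots,b)$, then $-b^\dagger$ has curvature $-\mathsf m(b)^\dagger$. We put $(L,b)^\dagger=(L^\dagger,-b^\dagger)$.
\item[(D2)] At $r=0$ the objects $R$ and $R^\dagger$ are the same brane, so are canonically isomorphic. Under this isomorphism $\dagger$ acts as the identity on $HF^*(R,R)=H^*(R)$.
\item[(D3)] In the exact category with rank one local systems, $(R,\rho)^\dagger=(R^\dagger,\rho^{-1})$, since reflection reverses the boundary of a disc.
\end{itemize}
Moreover $L_{-k}^\dagger$ and $L_k$ are the same graded brane. Indeed, for $k>0$ the groups $HF^*(L_{-k},L_0)$ and $HF^*(L_0,L_k)$ are both non-zero and concentrated in degree zero.

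\begin{definition}
A bounding cochain $b$ on $R$, with coefficients in $\fm$, is \emph{self-dual} if the canonical isomorphism modulo $\fm$ lifts to a closed morphism $e\colon(R,b)\to(R,b)^\dagger$ of $\cF_\OO$. By Nakayama's lemma $e$ is then an isomorphism.
\end{definition}

\begin{theorem}\label{thm:bc}
In every characteristic, $R$ admits a self-dual bounding cochain.
\end{theorem}

\begin{proof}
We treat one component at a time, and call it $R$. Let $\mathsf k$ be $\Bbbk$ if $2\neq0$ in $\Bbbk$, and the ring $\widehat\ZZ_2$ of $2$-adic integers otherwise. Put $A=\mathsf k[[r]]$.

A bounded complex of finite free $\mathsf k$-modules is the sum of a contractible complex and one whose differential vanishes over the residue field. We apply homological perturbation \cite[\S5.4]{FOOO} to the subcategory of $\cF$ over $A$ with objects $R$ and $R^\dagger$, using on $\hom(R^\dagger,R^\dagger)$ the splitting transported from $\hom(R,R)$. Then (D1) and (D2) still hold. We may thus assume that
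\[
C^i=\hom^i(R,R)\quad\text{and}\quad \bar C^i=\hom^i(R,R^\dagger)
\]
have rank equal to the $i$th Betti number of $R$ over the residue field. In particular $\bar C^0$ is generated by one element $e$, which at $r=0$ is closed and represents the canonical isomorphism. We must solve
\begin{equation}\label{eq:system}
\mathsf m(b)=0\in C^2,\qquad \mathsf s(b):=\mu^1_{b,-b^\dagger}(e)=0\in\bar C^1 .
\end{equation}

\emph{Step 1: inverting two.} Let $K$ be the fraction field of $\mathsf k$. We claim that \eqref{eq:system} has a solution with coefficients in the ideal $(r)$ of $K[[r]]$. Let $d$ be the differential at $r=0$. The chain map
\[
\ell\colon C\to\bar C,\qquad \ell(c)=e\circ c+c^\dagger\circ e
\]
at $r=0$ induces multiplication by $2$ on $H^*(R;K)$, by (D2). So it is a quasi-isomorphism.

Suppose that $b$ solves \eqref{eq:system} modulo $(r)^a$, starting with $b=0$ and $a=1$, and compute modulo $(r)^{a+1}$. The $A_\infty$ relations and (D1) give $d\mathsf m=0$ and $d\mathsf s=-\ell(\mathsf m)$. Hence $\mathsf m=dc_1$ for some $c_1$. Then $\mathsf s+\ell(c_1)$ is closed, and since $d\bar C^0=0$ it equals $\ell(c_2)$ for a closed $c_2$. Adding an element $c$ of order $a$ to $b$ changes $(\mathsf m,\mathsf s)$ by $(dc,-\ell(c))$. So $b+c_2-c_1$ solves \eqref{eq:system} to the next order, and the claim follows. If $2\neq0$ in $\Bbbk$, substituting $r_j=q^{a_j}$ gives a solution over $\OO$.

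\emph{Step 2: finiteness.} Now let $\mathsf k=\widehat\ZZ_2$. Regard the coordinates $b_1,\dots,b_s$ of $b$ as variables, and put
\[
T=A[[b_1,\dots,b_s]]/(\mathsf m(b),\mathsf s(b)).
\]
We claim that $T$ is a finite $A$-module. By completeness it suffices to show that $T/(2,r)$ is Artinian. If it is not, it has a local homomorphism to $\FF[[\varpi]]$, for a finite field $\FF$ of characteristic two, which does not kill $b$. This is a non-zero bounding cochain $b$ in the exact category, with $(R,b)\cong(R,b)^\dagger$.

In the exact category, the local systems on $R$ form a subcategory quasi-equivalent to the one defined by simplicial cochains \cite{Ab11,Ab12}. For a simplicial cochain, the Maurer--Cartan equation says that $1+b$ is a multiplicative cocycle. So $(R,b)\cong(R,\rho)$ for a rank one local system $\rho$ with holonomy in $1+\varpi\FF[[\varpi]]$. By (D3) we get $(R,\rho)\cong(R,\rho^{-1})$, whence $H^0(R;\rho^2)\neq0$ and $\rho^2=1$. In a domain of characteristic two this forces $\rho=1$.

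Thus $(R,b)\cong(R,0)$, which means that the generator $\mathbf 1$ of $C^0$ is closed for $\mu^1_{b,0}$. But the lowest order term of $\mu^1_{b,0}(\mathbf 1)$ is the lowest order term of $b$. This is a contradiction.

\emph{Step 3: specialisation.} Step 1 gives an $A$-algebra homomorphism $T\to\QQ_2[[r]]$. So $A\to T$ is injective, and by Step 2 it is an integral extension. As $\KK$ is algebraically closed, the homomorphism $A\to\OO$ with $2\mapsto0$ and $r_j\mapsto q^{a_j}$ extends to $T\to\KK$. Its image is integral over $\OO$, so lies in $\OO$. The preimage of $\fm$ lies over the maximal ideal of $A$, so it is the maximal ideal of $T$. The homomorphism is therefore continuous, and the images of the $b_i$ lie in $\fm$ and solve \eqref{eq:system}.

Finally, \cite{PS} requires bounding cochains to be cohomologically unital, and this is automatic here. Since $C^0$ has rank one, we can scale its generator $\mathbf 1$ to be idempotent for the deformed product. Its differential $v$ then satisfies $v=v\circ\mathbf 1+\mathbf 1\circ v$. A non-zero leading term of $v$ would be equal to twice itself, so $v=0$. A closed idempotent which lifts the unit is a cohomological unit.
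\end{proof}

\section{Intersections of $R$ with the spheres $L_k$}\label{sec:exact}

In this section Floer cohomology is taken in the exact category of $W'$, that is, at $r=0$, with coefficients in a field. We identify $R^\dagger=R$ and $L_{-k}^\dagger=L_k$.

\begin{proposition}\label{pro:exact}
Let $k>0$.
\begin{enumerate}
\item The group $HF^*(L_{-k},R)$ is concentrated in degree zero, and has dimension $h^0(\partial\mathbf P,\cO(2k))$. Each component of $R$ which meets $L_{-k}$ contributes a non-zero summand.
\item In characteristic two, if $x\in HF^0(L_{-k},R)$ is non-zero then so is $x^\dagger\circ x\in HF^0(L_{-k},L_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
After an anti-invariant exact modification, the Liouville form of $W'$ restricts to that of $U$ and still vanishes on $R$. By the integrated maximum principle \cite[Lemma~7.2]{AS}, all the strips and triangles below stay in $U$.

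\emph{The intersection.} By (G3), both $L_{-k}\cap R$ and $L_{-k}\cap L_k$ are defined by the condition $2k\,dh\in N$. So both are equal to the finite disjoint union of the compact sets
\[
Z_p=\{(u,-p/2):u\in B,\ k\,dh(\xi)=p/2\},\qquad p\in N .
\]
Suppose that $Z_p\neq\varnothing$. The convex function $kh-\langle\cdot,p/2\rangle$ on $M_\RR$ has a critical point, so it attains its minimum. Subtracting the minimum gives a function $g_p\geq0$ whose zero set on $B$ is $Z_p$. Near $Z_p$ every active $\alpha$ satisfies $\langle\alpha,p/2\rangle=k$ and $\langle\alpha,dg_p\rangle=0$. Hence, near $Z_p$,
\[
L^s=\{(u,\,-p/2-s\,dg_p(\xi)):u\in B\},\qquad 0\leq s\leq1,
\]
is a Lagrangian isotopy inside $U$ from $R$ to $L_{-k}$. It fixes $Z_p$, and its generating function on $L^s$ is a constant multiple of $g_p$.

Choose a Weinstein neighbourhood of $R$ in which $\tau$ acts by $-1$ on the fibres. Along $R$ the fibres are tangent to $\{du=0\}$, so near $Z_p$ each $L^s$ is a graph. We normalise signs so that the Floer complex of the graph of $-df$ with the zero section is the Morse cochain complex of $f$. Then near $Z_p$ the spheres $L_{-k}$ and $L_k$ are the graphs of $-df$ and $df$, where $f$ is the integral over $s$ of the generating function. So $f$ and $df$ both vanish precisely on $Z_p$. Either $f\geq0$ for all $p$, or $f\leq0$ for all $p$.

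\emph{The Floer groups.} Perturb $f$ slightly near each $Z_p$ to a Morse function $f'$, and let $L$ be the resulting perturbation of $L_{-k}$. Both $CF^*(L,R)$ and $CF^*(L,\tau L)$ are generated by the critical points of $f'$. Lifting a strip to the universal cover of $N\otimes\CC^*$ shows that its two ends have the same label $p$. The action is constant on $Z_p$, being a fixed multiple of the minimum of $kh-\langle\cdot,p/2\rangle$. So all strips have small energy and remain near some $Z_p$, where Floer theory reduces to Morse theory \cite{Fl}.

Both Floer groups are therefore direct sums over the components $G$ of $\{|f|\leq\eta\}$, for small $\eta>0$. Suppose that the grading of $L_{-k}$ on $G$ differs from its grading as a graph by $m_G$. A critical point of index $i$ then has degree $i+m_G$ in $CF^*(L,R)$ and degree $i+2m_G$ in $CF^*(L,\tau L)$.

First use coefficients in $\FF_2$. By Theorem~\ref{thm:GHHPS}(a), the groups $HF^*(L_{-k},L_k)$ and $HF^*(L_{-k},L_0)$ are non-zero and concentrated in degree zero. If $f\leq0$, the contribution of $G$ is a shift of $H^*(G,\partial G)$, which is non-zero in degree $n$. For $G\subset L_0$ we would get $n+2m_G=n+m_G=0$, which is absurd. So $f\geq0$, and
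\begin{equation}\label{eq:local}
HF^*(L_{-k},R)\cong\bigoplus_GH^{*-m_G}(G),\qquad HF^*(L_{-k},L_k)\cong\bigoplus_GH^{*-2m_G}(G).
\end{equation}
It follows that $m_G=0$ and $H^1(G;\FF_2)=0$ for all $G$. In particular the spin structures agree on $G$, so \eqref{eq:local} holds over any field. The two groups are isomorphic, and (1) follows from Theorem~\ref{thm:GHHPS}(a).

\emph{The product.} There are no generators of negative degree, and those of degree zero are the local minima $x_i$ of $f'$. Choose the almost complex structure to be standard at these points and generic elsewhere. After diagonalising the Hessian, the linearised operator of the constant triangle at $x_i$, with sides on $L$, $R$ and $\tau L$, is a sum of rank one problems of index zero. So this triangle is regular. Constant triangles at the other critical points have outputs of positive degree, so they cannot occur in a limit of triangles with output of degree zero. Hence the product in degree zero is computed by counting unperturbed triangles.

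Let $\mathsf a$ be a primitive of the Liouville form on $L$. Then $0$ and $-\mathsf a\circ\tau$ are primitives on $R$ and $\tau L$. Changing the sign of $\mathsf a$ if necessary, a triangle with inputs $x_i,x_j$ and output $x_l$ has area $2\mathsf a(x_l)-\mathsf a(x_i)-\mathsf a(x_j)$. Let $x=\sum c_ix_i$ be a non-zero cocycle. Among the $l$ with $c_l\neq0$ choose one minimising $\mathsf a(x_l)$. Only the constant triangle contributes to the coefficient of $x_l$ in $x^\dagger\circ x$, which is therefore $c_l^2\neq0$. There are no coboundaries in degree zero, so this proves (2).
\end{proof}

\begin{lemma}\label{lem:meets}
For every component $R_j$ of $R$ there is $k>0$ with $HF^0(L_{-k},R_j)\neq0$.
\end{lemma}

\begin{proof}
The component $R_j$ meets $H$, and hence $U$. The Liouville flow commutes with $\tau$, so $R_j$ contains a point $(u,\theta)$ of the skeleton. Here $\theta$ is $2$-torsion. By (G2) we can move $u$, staying in $R_j$, until $\xi$ lies on a ray $\RR_{>0}\alpha$ with $\langle\alpha,\theta\rangle\in\ZZ$. By (G1), $\alpha$ is the only active vertex on some connected neighbourhood $B'\subset B$ of this point. So $B'\times\{\theta\}\subset R_j$.

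Since $\langle\alpha,2\theta\rangle$ is even, for large $k$ there is $p\in N$ with $p/2\equiv\theta$ such that $p/2k$ is in the relative interior of the facet of $-\nabla$ dual to $\alpha$. Near $B'$ the function $h$ is the mollified support function of this facet, if $B'$ and $\delta$ are small. The difference of that function and $\langle\cdot,p/2k\rangle$ descends to a proper convex function on $M_\RR/\RR\alpha$. By scaling, it has a minimum at distance $O(\delta)$ from the origin. So for small $\delta$ the set $Z_p$ meets $B'\times\{\theta\}$. Shrinking $\delta$ changes $L_{-k}$ by an exact isotopy, and we conclude by Proposition~\ref{pro:exact}(1).
\end{proof}

\section{The vector bundle mirror to $R$}\label{sec:bundle}

From now on $R$ and the $L_k$ carry bounding cochains, and $\Hom^*$ denotes the cohomology of a morphism complex in the deformed category. We shall use the following observation repeatedly. Consider a bounded complex of finite free $\OO$-modules whose reduction modulo $\fm$ does not have cohomology in two consecutive degrees. Splitting off a contractible summand leaves a complex with zero differential. So its cohomology is free and commutes with base change.

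\begin{theorem}\label{thm:bundle}
For every bounding cochain $b$ on $R$ there is a vector bundle $\cE$ of rank $2^n$ on $X$ with $(R,b)\cong\Phi(\cE)$, and $h^i(\cE(k))=h^i(\cO_X(2k))$ for all $i$ and all $k\neq0$. The components $R_j$ of $R$ give a decomposition $\cE=\bigoplus\cE_j$ into simple bundles with $\Ext^*(\cE_i,\cE_j)=0$ for $i\neq j$.
\end{theorem}

\begin{proof}
Let $k>0$. By Proposition~\ref{pro:exact}(1), $\Hom^*(L_{-k},R)$ is concentrated in degree zero and has dimension $h^0(\cO_X(2k))$. Modulo $\fm$, Poincar\'e duality \cite[\S12e]{Se08} shows that $\Hom^*(R,L_{-k})$ is concentrated in degree $n$ and that composition
\begin{equation}\label{eq:pairing}
\Hom^n(R,L_{-k})\otimes\Hom^0(L_{-k},R)\longrightarrow\Hom^n(L_{-k},L_{-k})
\end{equation}
is a perfect pairing. Applying $\dagger$ modulo $\fm$ shows that $\Hom^*(L_k,R)$ is also concentrated in degree $n$, with the same dimension. By the observation above, all these statements hold over $\OO$ and over $\KK$.

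As $X$ is smooth and projective and $\cF_\KK$ has finite-dimensional morphism spaces, $\Phi$ has a right adjoint. Let $\cE_j\in D^b(X)$ be the image of $R_j$ under it, and put $\cE=\bigoplus\cE_j$. Then $H^*(X,\cE(k))=\Hom^*(L_{-k},R)$ for all $k\in\ZZ$, which gives the stated dimensions. For $k\gg0$ these groups lie in degree zero, so $\cE$ is a sheaf by Serre vanishing. For $k\ll0$ they lie in degree $n$, so by Serre duality the derived dual of $\cE$ is also a sheaf. Hence $\cE$ is locally free. Its Hilbert polynomial shows that its rank is $2^n$.

It remains to see that the counit $\varepsilon\colon\Phi(\cE_j)\to R_j$ is an isomorphism. It induces isomorphisms on $\Hom^*(L_{-k},-)$. The pairing \eqref{eq:pairing} is perfect for $R_j$, and also for $\Phi(\cE_j)$ by Serre duality. So $\varepsilon$ induces isomorphisms on $\Hom^*(-,L_{-k})$ for $k>0$. The bundles $\cO(-k)$ split-generate $D^b(X)$, so the cone of $\varepsilon$ is orthogonal to the image of $\Phi$ on both sides. Therefore
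\[
R_j\cong\Phi(\cE_j)\oplus\operatorname{Cone}(\varepsilon).
\]
Since $R_j$ is connected, $\Hom^0(R_j,R_j)=\KK$, so one of the two summands is zero. By Lemma~\ref{lem:meets} it is the cone. The bundles $\cE_j$ are thus simple, and they are orthogonal because the $R_j$ are disjoint.
\end{proof}

\section{The Frobenius morphism and Hodge numbers of $X$}\label{sec:frob}

In this section $\Bbbk=\FF_2$. Replacing $\cO(1)$ by a power, and re-indexing the $L_k$ accordingly, we assume that the graded $\OO$-algebra
\[
\textstyle S=\bigoplus_{k\geq0}H^0(\cX,\cO(k))
\]
is generated in degree one. We have $\Hom^0(L_i,L_j)=S_{j-i}$ over $\OO$ for $i\leq j$. The reduction $\bar S=S/\fm S$ is the homogeneous coordinate ring of $\partial\mathbf P$.

\subsection{Conjugation is mirror to dualisation}

\begin{lemma}\label{lem:derivation}
Every degree zero derivation of $\bar S$ over $\OO/\fm$ is diagonal in the monomial basis.
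\end{lemma}

\begin{proof}
Let $\partial$ be such a derivation. The ring $\bar S$ is reduced, so each minimal prime is the annihilator of an element $a$. If $xa=0$ then $\partial(x)a^2=0$, and so $\partial(x)a=0$. Thus $\partial$ preserves the minimal primes, and hence their sums. It therefore acts on the normal toric ring of each component of $\partial\mathbf P$, preserving the ideal of each toric divisor. For a monomial $z$ of that ring, $\partial(z)/z$ is regular in codimension one and of degree zero, so it is a constant. This constant is the coefficient of $z$ in $\partial(z)\in\bar S$, so it does not depend on the component.
\end{proof}

\begin{proposition}\label{pro:dual}
There are isomorphisms $\iota_i\colon L_i^\dagger\to L_{-i}$ over $\OO$, lifting the canonical ones, such that for all $i<j$ and $s\in\Hom^0(L_i,L_j)=S_{j-i}$
\[
\iota_i\circ s^\dagger\circ\iota_j^{-1}=s\quad\text{in }\Hom^0(L_{-j},L_{-i})=S_{j-i}.
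\]
\end{proposition}

\begin{proof}
The canonical isomorphisms lift because the $L_i$ are spheres of dimension $n\geq3$. Choose any lifts, and let $\gamma_{ij}(s)$ denote the left hand side. Then $\gamma_{il}(ss')=\gamma_{ij}(s)\gamma_{jl}(s')$.

We first show that $\gamma_{ij}\equiv\mathrm{id}$ modulo $\fm$. The involution $\tau$ acts by $-1$ on $\pi_1(N\otimes\CC^*)$, and $\dagger$ reverses arrows. So the reduction of $\gamma_{ij}$ preserves the grading by $N$, up to a translation depending on the lifts of the spheres to the universal cover. The set of weights is finite and non-empty, so this translation is zero. By Theorem~\ref{thm:GHHPS}(a) the weight spaces are lines. The reduction is defined over $\FF_2$, so it is the identity on each of them.

Put $g_i=\gamma_{i,i+1}\in GL(S_1)$. As $S$ is commutative, $g_i(s)g_{i+1}(s')=g_i(s')g_{i+1}(s)$. So $g_{i+1}(s)/g_i(s)$ is a rational function on $X$ which does not depend on $s$. Multiplication by it preserves the finite-dimensional space $S_1\otimes\KK$, so it is a constant, which lies in $1+\fm$. After rescaling the $\iota_i$ by elements of $1+\fm$, all the $g_i$ are equal. Then the $\gamma_{ij}$ are the components of one graded automorphism $g\equiv\mathrm{id}$ of $S$. A further rescaling multiplies $g|_{S_1}$ by any element of $1+\fm$. So we may assume that its first diagonal entry is $1$, in a basis lifting the monomials.

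Suppose that $g\neq\mathrm{id}$. Write $g=\mathrm{id}+\pi\nu$, with $\pi\in\fm$ and $\nu$ an endomorphism of $S$ whose reduction $\bar\nu$ is non-zero on $\bar S_1$. Then $\bar\nu$ is a derivation. By Lemma~\ref{lem:derivation} it is diagonal on $\bar S_1$, and it has both a zero entry and a non-zero entry. For $a\geq0$ and odd $l$ we have
\[
g^{2^al}\equiv\mathrm{id}+\pi^{2^a}\nu^{2^a}\pmod{\pi^{2^a}\fm},
\]
which is not a scalar on $S_1$. So $g$ induces an automorphism of $(X,\cO(1))$ of infinite order. The linear algebraic group of such automorphisms then contains $\mathbb G_a$ or $\mathbb G_m$, and $X$ is birationally ruled. This is impossible, as $X$ is smooth with trivial canonical bundle.
\end{proof}

\subsection{The squaring map}

\begin{theorem}\label{thm:frob}
If $b$ is a self-dual bounding cochain on $R$, then $(R,b)\cong\Phi(\Fr_*\cO_X)$.
\end{theorem}

\begin{proof}
Let $\cE$ be the bundle of Theorem~\ref{thm:bundle}, and let $e\colon R\to R^\dagger$ be the self-duality. For $k>0$ let $M_k=\Hom^0(L_{-k},R)$, taken over $\OO$. This is a free module of the same rank as $S_{2k}$, and $M_k\otimes\KK=H^0(\cE(k))$. The map
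\[
y\longmapsto\iota_{-k}\circ y^\dagger\circ e
\]
is a bijection from $M_k\otimes\KK$ to $\Hom^0(R,L_k)\otimes\KK=H^0(\cE^\vee(k))$. By Proposition~\ref{pro:dual} these maps commute with multiplication by $S$. So they define an isomorphism $\cE\to\cE^\vee$, that is, a non-degenerate bilinear form $\beta$ on $\cE$. On sections,
\[
\beta(x,y)=\iota_{-k}\circ y^\dagger\circ e\circ x\in S_{2k}\qquad(x,y\in M_k).
\]
The form is the orthogonal sum of its restrictions $\beta_j$ to the $\cE_j$, because the $R_j$ are disjoint. Since $\cE_j$ is simple, the transpose of $\beta_j$ is $c\beta_j$ for a constant $c$ with $c^2=1$. In characteristic two $c=1$, so $\beta$ is symmetric.

It follows that $Q(x)=\beta(x,x)$ is additive, and it satisfies $Q(fx)=f^2Q(x)$ for local functions $f$. In other words, $Q$ is a homomorphism of $\cO_X$-modules
\[
Q\colon\cE\longrightarrow\Fr_*\cO_X .
\]
Twisting by $\cO(k)$ and taking sections gives the map $Q\colon M_k\otimes\KK\to S_{2k}\otimes\KK$ of \eqref{eq:square}. A non-zero element of the source is a multiple of some $x\in M_k$ with non-zero reduction $\bar x$. The reduction of $Q(x)$ is $\bar x^\dagger\circ\bar x$, which is non-zero by Proposition~\ref{pro:exact}(2). So $Q$ is injective on sections. It is semilinear over the perfect field $\KK$, and the two spaces have the same dimension, so it is bijective. This holds for all $k>0$, and hence $Q$ is an isomorphism of sheaves.
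\end{proof}

\subsection{Floer cohomology and Hodge cohomology}
We write $HF^*(R,R)$ for the Floer cohomology over $\KK$ of $R$ in the compact manifold $\bX$, with a self-dual bounding cochain.

\begin{corollary}\label{cor:ss}
There is an isomorphism of algebras $HF^*(R,R)\cong\Ext^*(\Fr_*\cO_X,\Fr_*\cO_X)$. There is a spectral sequence, linear up to the Frobenius automorphism of $\KK$,
\[
E_1^{p,q-p}=H^q(X,\Omega_X^p)\;\Longrightarrow\;HF^q(R,R).
\]
Its first differential sends the class $c_1(\mathcal L)\in H^1(X,\Omega_X^1)$ of a line bundle to $c_1(\mathcal L)^2$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem~\ref{thm:frob}. We have seen that $\Fr_*\cO_X$ is self-dual, so
\[
HF^*(R,R)\cong H^*(X,\Fr_*\cO_X\otimes\Fr_*\cO_X)=H^*(Z,\cO_Z),
\]
where $Z$ is the fibre product of $\Fr$ with itself. This is a thickening of the diagonal, whose structure sheaf is locally $\cO_X[t_1,\dots,t_n]/(t_1^2,\dots,t_n^2)$. Its nilradical $I$ satisfies $I^p/I^{p+1}=\Omega_X^p$, and the $I$-adic filtration gives the spectral sequence.

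The bundle $\mathcal L\boxtimes\mathcal L^{-1}$ on $Z$ has a \v Cech cocycle $1+w_{ab}$, where $w_{ab}\in I$ represents $c_1(\mathcal L)$ modulo $I^2$. The cocycle condition reads $w_{ac}-w_{ab}-w_{bc}=w_{ab}w_{bc}$, which is the formula for the differential.
\end{proof}

The same squaring map on divisor classes was found topologically in \cite{AP19}.

\section{Application to the mirror quintic}\label{sec:quintic}

Let $\mathbf P=\PP^4$. We identify the lattice points of $\nabla$ with the vectors $p=(p_i)_{i\in\FF_5}$ of non-negative integers with sum $5$. Then $P$ consists of the vectors with at least two zero entries, and it generates $N$. Each facet has four interior lattice points which are not in $P$, so no triangulation with vertices $P$ is unimodular. Condition (H2) in characteristic two therefore needs a proof.

\begin{lemma}\label{lem:odd}
There is a non-empty open set of $\kappa$ which satisfy \textup{(H1)}, induce the standard triangulation on each two-dimensional face of $\nabla$, and give only simplices of odd volume.
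\end{lemma}

\begin{proof}
Let $g$ be a generic function supported on the points with non-zero entries $3,1,1$. Let $\eta$ be supported on the points with non-zero entries $2,2,1$. At such a point put $\eta=0$ if the position of the entry $1$ is the midpoint in $\FF_5$ of the positions of the two zeros, and $\eta=9$ otherwise. With $c$ large, $\epsilon$ small and $g'$ generic, take
\[
\textstyle\kappa_p=c+\sum_ip_i^2+\epsilon g(p)+\epsilon^2\eta(p)+\epsilon^3g'(p).
\]
The constant $c$ ensures that $\Sigma_\kappa$ refines the face fan. The quadratic term ensures that every point of $P$ is a vertex, and gives the standard triangulation on two-dimensional faces. The last term makes $\Sigma_\kappa$ simplicial. Since $\eta$ is invariant under translations of $\FF_5$, it suffices to consider the facet $p_0=0$. The quadratic term subdivides it into the following cells:
\begin{itemize}
\item $22$ tetrahedra of volume $1$, $4$ octahedra of volume $4$ and $12$ square pyramids of volume $2$, each spanned by the points of $P$ in a box $\{a_i\leq p_i\leq a_i+1\}$;
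\item $4$ cupolas of volume $10$, each spanned by the nine points of $P$ nearest to an interior point;
\item a truncated tetrahedron of volume $23$, spanned by the permutations of $(2,2,1,0)$.
\end{itemize}
These volumes add up to $125$, so the list is complete. In cells of the first kind every lattice tetrahedron has volume $1$.

A cupola is the convex hull of a hexagon and a unit triangle in adjacent lattice planes. The function $g$ subdivides it into a pyramid over the hexagon, and cells which contain at most an edge of the hexagon. The edges of the hexagon and the triangle are roots of $A_2$, so lattice tetrahedra in the latter cells have volume $1$. Each hexagon is a face of the truncated tetrahedron. If that cell is divided into tetrahedra of odd volume, then the hexagon is divided into triangles of odd area, and the pyramid into tetrahedra of odd volume.

It remains to treat the truncated tetrahedron. Relabel $1,2,4,3\in\FF_5$ as $1,2,3,4\in\ZZ/4$. In the coordinates $2-p_i$ the vertices are $v_{kl}=e_k+2e_l$ for $k\neq l$, and volume is one third of the absolute value of the determinant. We have $\eta(v_{k,k+1})=0$, and $\eta(v_{kl})=9$ otherwise. In each row below, the linear function agrees with $\eta$ at the four listed vertices and is smaller than $\eta$ at the other eight.
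\[
\begin{array}{c|c|c|c}
\text{vertices}&\text{linear function}&\text{volume}&\text{cyclic shifts}\\\hline
v_{12},v_{23},v_{34},v_{41}&(0,0,0,0)&5&1\\
v_{13},v_{23},v_{34},v_{41}&(1,-8,4,-2)&3&4\\
v_{13},v_{23},v_{34},v_{43}&(-3,-12,6,-3)&1&4\\
v_{13},v_{23},v_{31},v_{41}&(3,-6,3,-6)&1&2
\end{array}
\]
These eleven tetrahedra have total volume $23$, so they form the subdivision induced by $\eta$.
\end{proof}

\begin{corollary}\label{cor:quintic}
Let $\bX$ be the mirror quintic with $\kappa$ as in Lemma~\ref{lem:odd}, and let $\Bbbk$ be $\QQ$ or $\FF_2$. Then $R$ has two components, the sphere $L_0$ and a component $R'$. With a self-dual bounding cochain, $R'$ is mirror to a simple vector bundle $\cE'$ of rank seven on the quintic $X$, with
\[
\Ext^*(\cO_X,\cE')=\Ext^*(\cE',\cO_X)=0.
\]
In characteristic two, $\cE'\cong\Fr_*\cO_X/\cO_X$, and the spectral sequence gives an isomorphism $HF^1(R,R)\cong H^1(X,\Omega^2_X)$ of spaces of dimension $101$.
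\end{corollary}

\begin{proof}
A smooth quintic threefold has the same Hodge numbers in every characteristic. In characteristic two, Corollary~\ref{cor:ss} therefore gives $\dim HF^0(R,R)\leq h^{0,0}+h^{3,0}=2$. So $R$ has at most two components. The component $L_0$ is mirror to $\cO_X$ and the total rank is eight, so there is a second one. Theorem~\ref{thm:bundle} now gives the assertions about $\cE'$ in both characteristics.

In characteristic two $H^0(\Fr_*\cO_X)$ is spanned by $1$, which identifies $\cE'$ with $\Fr_*\cO_X/\cO_X$. The terms of the spectral sequence of total degree one are $H^1(\Omega_X^1)$ and $H^1(\Omega_X^2)$. The first is spanned by the hyperplane class. Its square is non-zero because $5$ is odd, so this term does not survive. The second survives, since $H^0(\Omega_X^1)=H^2(\Omega^3_X)=0$ and all differentials vanish on $H^0(\cO_X)$.
\end{proof}

\begin{remark}\label{rem:b1}
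In \cite{AP} the rank seven sheaf is also predicted to be spherical, on the basis of a computation according to which the topological model of $R'$ is a rational homology sphere. We have not used that computation, and its conclusion does not hold for the algebraic real locus. Indeed, let $z^\alpha$ be the character of order $p_0-1$ along $D_p$. Two boundary divisors of $\bX$ meet only if they are adjacent in a two-dimensional face, so the zeros and poles of $z^\alpha$ are disjoint. Thus $z^\alpha$ is a real morphism $\bX\to\PP^1$. A general real fibre of the ruled surface $D_{(1,4,0,0,0)}$ is a section of it, so $H^1(R';\QQ)\neq0$. Whether $\cE'$ is spherical in characteristic zero therefore depends on holomorphic discs, and we do not decide it here.
\end{remark}

\end{document}
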